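\documentclass[onecolumn,prb]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\epsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\feq}{f_{\rm eq}}
\newcommand{\xP}{x_{\rm P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Var}{\mathop{\rm Var}}
\newcommand{\Cov}{\mathop{\rm Cov}}

\begin{document}

\title{Extensive Quenched Complexity in the Whole Spin-Glass Phase of the
Sherrington-Kirkpatrick Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The quenched complexity of the Sherrington-Kirkpatrick model is proved to
be positive throughout the spin-glass phase, with or without a magnetic
field. At every free energy $f$ in an interval just above the equilibrium
value $\feq$, a typical sample has exponentially many exact, nondegenerate
solutions of the Thouless-Anderson-Palmer equations that satisfy the Plefka
criterion strictly. Their Plefka parameter grows as $\sqrt{f-\feq}$. The
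lower bound on their complexity grows linearly, with $19/20$ of the slope
of the supersymmetric solution. The proof uses the known structure of the
Parisi measure and a conditional second moment. It does not rely on the
replica trick or on numerical input.
\end{abstract}

\maketitle

\section*{Introduction}

The states of the Sherrington-Kirkpatrick (SK) model\cite{SK} are described
by solutions of the Thouless-Anderson-Palmer (TAP) equations.\cite{TAP}
A solution is physically acceptable only if its Plefka parameter $\xP$ is
non-negative.\cite{Plefka} The usual picture of the frozen phase is that a
typical sample has exponentially many acceptable solutions. The growth rate
of their number at free energy $f$ is the {\em quenched complexity}
$\Sigma(f)$.

The action that counts TAP solutions has a Becchi-Rouet-Stora-Tyutin (BRST)
supersymmetry. At the annealed level one saddle point breaks it\cite{BM}
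and another preserves it.\cite{CGPM} Crisanti, Leuzzi, Parisi and
Rizzo\cite{CLPR} computed the supersymmetric complexity at the quenched
level, with full replica symmetry breaking (FRSB). Their curve leaves
$\feq$ with slope $\beta x_c$, where $x_c$ is the breaking point of the
Parisi solution. They found that it has $\xP<0$ at every $f>\feq$, and
rejected it. They asked whether breaking the supersymmetry gives an
extensive complexity that reaches down to $\feq$, with a positive $\xP$
that tends to zero there.

The question has since been studied with replicas. Broken supersymmetry was
related to a soft mode of the states,\cite{ABM,MLC} and De Chirico and
Leuzzi recently solved the two-group FRSB equations down to
$\feq$.\cite{DCL} Their computation gives a whole curve, but it rests on the
replica continuation and on an Ansatz. Rigorous work on the Ising TAP
landscape has addressed annealed and conditionally annealed
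counts,\cite{FMM,Bou1} and the exponentially small probability of finding a
state below $\feq$.\cite{Bou2,Pei} Neither gives a lower bound on the count
in a typical sample. Second moment results are available for spherical pure
$p$-spin models\cite{Subag} and for configurations stable under single spin
flips.\cite{flip} To our knowledge, positivity of the quenched TAP
complexity of the SK model has not been proved at any nonzero temperature.

In this paper we prove it in the whole spin-glass phase. We construct one
ancestor magnetization, with self-overlap slightly below the
Edwards-Anderson value, and count the solutions that descend from it. Their
single-site distribution is the Parisi one, deformed by a third-order
differential operator. The deformation makes $\xP$ positive and at the same
time produces a positive complexity.

Several tools are borrowed. The ancestor comes from the iterations of
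Bolthausen\cite{Bolt1} and Montanari,\cite{Mon} which Sellke combined in a
field.\cite{Sel} Second moments conditioned on such iterations go back to
Refs.~[\onlinecite{Bolt2,DS}]. Frieze\cite{Frieze} introduced the use of
concentration to strengthen a second moment bound. Gaussian comparison was
applied to TAP Hessians in Ref.~[\onlinecite{CFM}]. The structure of the
Parisi measure is taken from two recent papers of Lopatto.\cite{Lop1,Lop2}

In Sec.~\ref{s:def} we state the result and the facts we quote. The
deformed distribution is built in Sec.~\ref{s:site}. In
Sec.~\ref{s:quenched} the second moment is reduced to a two-replica
potential, whose sign is determined in Sec.~\ref{s:pot}. The Hessian is
studied in Sec.~\ref{s:hess}, and the proof is completed in
Sec.~\ref{s:count}. A random matrix estimate is proved in the Appendix.

\section{The SK Complexity and the FRSB Solution}
\label{s:def}

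\subsection{Definitions and Result}

The Hamiltonian is $-\sum_{i<j}J_{ij}\sigma_i\sigma_j-h\sum_i\sigma_i$,
with $h\ge0$ and independent centered Gaussian couplings of variance $1/N$.
For vectors we write $\ip{v}{v'}=N^{-1}\sum_iv_iv'_i$ and
$|v|^2=\ip vv$. We set $m_i=\tanh y_i$ and $\chi(y)=1-\tanh^2y$. The TAP
free energy per spin, the TAP equations and the Plefka parameter are
\begin{align}
-\beta f(m)&=\frac\beta2\ip{m}{Jm}+\beta h\ip m1
+\frac1N\sum_i(\log2\cosh y_i-y_im_i)+\frac{\beta^2}4(1-|m|^2)^2,\\
{\cal T}(y)&\equiv y+\beta^2(1-|m|^2)m-\beta Jm-\beta h=0,\label{TAP}\\
\xP(m)&=1-\frac{\beta^2}N\sum_i\chi(y_i)^2 .
\end{align}
Let $\chi$ also denote the diagonal matrix with entries $\chi(y_i)$. The
Jacobian of $\cal T$ is $1+{\sf A}\chi$ and the Hessian of $N\beta f$ is
$\chi^{-1}+{\sf A}$, where
\begin{equation}
{\sf A}=\beta^2(1-|m|^2)-\beta J-2\beta^2mm^T/N .
\end{equation}
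Let ${\cal N}(f,\delta)$ be the number of isolated solutions with
$|f(m)-f|<\delta$ and $\xP(m)>0$. With an overbar for the disorder average,
the quenched complexity is
\begin{equation}
\Sigma(f)=\lim_{\delta\to0}\liminf_{N\to\infty}\frac1N\,
\overline{\log[1+{\cal N}(f,\delta)]} .
\end{equation}

By the spin-glass phase we mean the set of $(\beta,h)$, with $\beta$
finite, where the Parisi measure is not a point mass. It contains the half
line $h=0$, $\beta>1$ and the whole region below the de Almeida-Thouless
line.\cite{Ton} We denote by $q_*$ the Edwards-Anderson overlap, by $1-x_c$
its weight in the Parisi measure, and by $\E_*$ the average over the
equilibrium distribution of $y$, defined below.

\medskip\noindent{\bf Theorem.} {\em Let $(\beta,h)$ be in the spin-glass
phase. There are $f_1>\feq$, $c>0$ and positive functions $S(f)$ and
$\xP(f)$ on $(\feq,f_1)$ that satisfy, as $f\to\feq$,
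\begin{align}
S(f)&=\frac{19}{20}\,\beta x_c\,(f-\feq)
\left[1+O\big((f-\feq)^{1/6}\big)\right],\label{mainS}\\
\xP(f)^2&=16\beta^5\,\frac{1-x_c}{x_c}\,\E_*\big[\chi^3(1+3m^2)\big]\,
(f-\feq)\left[1+O\big((f-\feq)^{1/6}\big)\right],\label{mainP}
\end{align}
and have the following property. For every $f\in(\feq,f_1)$ and $\delta>0$
there is $\gamma>0$ such that, with probability tending to one as
$N\to\infty$, Eq.~(\ref{TAP}) has at least $e^{NS(f)}$ solutions for which

(i) $|f(m)-f|<\delta$, $\xP(m)>0$ and $|\xP(m)-\xP(f)|<\delta$;

(ii) the Hessian has no eigenvalue in $(-\gamma,\gamma)$ and at most
$1/\gamma$ negative eigenvalues;

(iii) any two of them satisfy $|m-m'|\ge c(f-\feq)^{1/4}$.

\noindent In particular $\Sigma(f)\ge S(f)>0$ on $(\feq,f_1)$.}

\subsection{Marginal Stability of the FRSB Solution}

Let $x(t)$ be the distribution function of the Parisi measure. The Parisi
equation and the associated field process\cite{SD} are
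\begin{align}
\partial_t\phi&=-\tfrac12\beta^2\left[\phi''+x(t)\phi'^2\right],
&\phi(1,y)&=\log2\cosh y,\\
dX_t&=\beta^2x(t)\phi'(t,X_t)\,dt+\beta\,dW_t,&X_0&=\beta h,
\end{align}
where $W$ is a Brownian motion. Put $M_t=\phi'(t,X_t)$,
$\chi_t=\phi''(t,X_t)$ and $\Gamma(t)=\E M_t^2$. We quote three facts.

(a) The equilibrium free energy is given by\cite{Tal}
$-\beta\feq=\phi(0,\beta h)-\frac12\beta^2\int_0^1t\,x(t)\,dt$.

(b) All $y$-derivatives of $\phi$ are bounded, $\phi''>0$, and
$\Gamma(t)=t$ on the support of the Parisi measure. Moreover,\cite{AC} in
integrated form,
\begin{equation}
dM_t=\beta\chi_t\,dW_t,\quad \Gamma'=\beta^2\E\chi_t^2,\quad
\frac{d}{dt}\E\chi_t=-x\,\Gamma',\quad
\Gamma''=\beta^4\E\big[\phi'''^2-2x\chi_t^3\big].\label{ito}
\end{equation}

(c) In the spin-glass phase the support is an interval $[q_m,q_*]$ with
$q_m<q_*<1$. The measure has an atom at $q_*$ and a bounded density on
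$(q_m,q_*)$. This is Theorem~1.1 of Ref.~[\onlinecite{Lop1}] for $h=0$ and
Theorem~1.1 of Ref.~[\onlinecite{Lop2}] for $h>0$.

Thus $x_c=x(q_*^-)\in(0,1)$. For $t\ge q_*$ we have
$\phi=\log2\cosh y+\beta^2(1-t)/2$, and $\E_*$ is the average over
$y=X_{q_*}$. On $[0,q_m]$ the function $\Gamma$ is convex and tangent to
the diagonal at $q_m$, so $\Gamma(t)\ge t$ on $[0,q_*]$. Since $\Gamma'=1$
and $\Gamma''=0$ on the support, Eq.~(\ref{ito}) gives
\begin{equation}
\E\chi_t=\int_t^1x\quad(t\le q_*),\qquad
\E_*\chi'^2=2x_c\E_*\chi^3,\qquad
\Gamma_2\equiv-\Gamma''(q_*^+)=2\beta^4(1-x_c)\E_*\chi^3>0.\label{marg}
\end{equation}

The proof involves four small parameters, $\e$, $d$, $\gamma$ and $\eta$.
They are chosen in this order, and then $N\to\infty$. The symbol $o(1)$
refers to this last limit. Positive constants $c$ and $C$ depend only on
$(\beta,h)$ unless stated otherwise.

\section{The Single-Site Distribution}
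\label{s:site}

\subsection{Breaking the Supersymmetry}

The states will have self-overlap $q$ and their ancestor $q_0$, where
\begin{equation}
q=q_*+K_0\e^{3/2},\qquad q_0=q-\e\in(q_m,q_*).
\end{equation}
The constant $K_0>0$ is fixed below. Let $b$ denote the history of $W$ up to
time $q_0$, and let $p_0(y|b)$ be the conditional density of $X_q$. Since
$M$ is a martingale, the conditional means of $\tanh y$ and $y$ are
\begin{equation}
m_0=M_{q_0},\qquad y_0=X_{q_0}+\beta^2m_0\int_{q_0}^qx(t)\,dt.\label{y0}
\end{equation}
We deform $p_0$ without changing these two means. Define
\begin{equation}
LF=\chi'F'''-\chi''F'',\qquad \psi(y)=\log2\cosh y-\tfrac12y\tanh y .
\end{equation}
Direct differentiation, using $\psi''=-y\chi'/2$, gives
\begin{equation}
L1=Ly=L\tanh=0,\qquad L\tanh^2=4\chi^3(1+3m^2),\qquad
L\psi=-\tfrac12\chi'^2.\label{Lid}
\end{equation}
Let $\omega$ be a smooth cutoff with values in $[0,1]$, equal to one near
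the origin and supported in a small fixed interval $[-r_0,r_0]$. The density
$p(y|b)$ is defined by
\begin{equation}
\int pF\,dy=\int p_0\,\big[F+\varpi\,\omega(y-y_0)LF\big]\,dy,\qquad
\varpi=\frac{q-\Gamma(q)}{\E\int p_0\,\omega\,L\tanh^2dy}.\label{p}
\end{equation}
Its positivity is checked in Sec.~\ref{ss:exp}. By construction it has the
conditional means (\ref{y0}), and $\E\tanh^2y=q$. Since
$q-\Gamma(q)=\frac12\Gamma_2K_0^2\e^3+O(\e^{9/2})$, we can fix $K_0$ so that
\begin{equation}
\varpi=\tfrac14\kappa x_c\beta^6\e^3\,[1+O(\sqrt\e)],\qquad\kappa=\tfrac1{30}.
\label{varpi}
\end{equation}

\subsection{Plefka Parameter and Free Energy}

The Plefka parameter of this distribution is
\begin{equation}
\xP=1-\Gamma'(q)+O(\varpi)=\Gamma_2K_0\e^{3/2}+O(\e^3)>0.\label{xP}
\end{equation}
On a TAP solution the couplings can be eliminated from the free energy,
which becomes
\begin{equation}
-\beta f=\frac1N\sum_i\left[\psi(y_i)+\tfrac12\beta hm_i\right]
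+\frac{\beta^2}4(1-|m|^4).\label{fsite}
\end{equation}
Let $\Phi(t)$ be this expression evaluated on the law of $X_t$, with $|m|^2$
replaced by $t$. It\^o's formula and Eq.~(\ref{marg}) give
\begin{equation*}
\E\phi(q_*,X_{q_*})=\phi(0,\beta h)+\frac{\beta^2}2\int_0^{q_*}\!tx\,dt,\qquad
\E X_{q_*}M_{q_*}=\beta hM_0+\beta^2q_*(1-q_*)+2\beta^2\int_0^{q_*}\!tx\,dt,
\end{equation*}
so that $\Phi(q_*)=-\beta\feq$. For $t>q_*$ the identity
$\psi''+2m\psi'=m^2$ gives $\Phi'=\beta^2(\Gamma-t)/2$. Hence
$\Phi(q)=-\beta\feq+O(\e^{9/2})$. By Eqs.~(\ref{marg}) and (\ref{Lid}), the
free energy $f_\e$ of the distribution $p$ satisfies
\begin{equation}
\beta(f_\e-\feq)=\varpi x_c\,\E_*\chi^3\,[1+O(\sqrt\e)].\label{feps}
\end{equation}
It is continuous in $\e$, so it takes every value in an interval
$(\feq,f_1)$. For each $f$ in this interval we choose $\e$ with $f_\e=f$.
Equations (\ref{p}), (\ref{xP}) and (\ref{feps}) then give
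Eq.~(\ref{mainP}).

\subsection{Expansion around the Gaussian}
\label{ss:exp}

Let $0<\eta\le\e^2$, and introduce the rescaled variables
\begin{equation}
\sigma=\beta\sqrt\e,\qquad\xi=\frac{y-y_0}\sigma,\qquad
s(\xi)=\sqrt{1-\eta^2}\;\frac{\tanh y-m_0}{\sqrt\e},\qquad
{\cal O}=\xi s-s'.\label{vars}
\end{equation}
They satisfy
\begin{equation}
\E[\xi|b]=\E[s|b]=0,\qquad\E s^2=1-\eta^2,\qquad
\E s'=\bar c\equiv\beta(1-q)\sqrt{1-\eta^2}.\label{center}
\end{equation}
We define $u$ by $\E{\cal O}=(2-\eta^2)u$. Let $R(\xi)$ be the conditional
density of $\xi$ relative to the standard Gaussian measure ${\cal D}\xi$. A
function of $\xi$ is called $O(\e^k)$ if it is bounded by $\e^k$ times a
fixed polynomial in $|\xi|$, uniformly in $b$.

Let $H_k$ be the monic Hermite polynomials, and let $c_1(b)$ and $c_2(b)$ be
the coefficients of $H_1$ and $H_2$ in $s$. Then
\begin{equation}
c_1=\beta\chi(y_0)+O(\e),\qquad c_2=\tfrac12\beta^2\sqrt\e\,\chi'(y_0)+O(\e^{3/2}).
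\end{equation}
We claim that $|\log R|\le C(1+|\xi|)$ and
\begin{equation}
\log R=u\,c_1H_2+\left(\tfrac23+\kappa\right)u\,c_2H_3+O(\e^2),\qquad
u=u_0[1+O(\sqrt\e)],\quad u_0\equiv\tfrac12\beta x_c\e.\label{logR}
\end{equation}
The supersymmetric weight of Ref.~[\onlinecite{CLPR}] is a Gaussian times a
power of $\cosh y$, and would give the coefficient $2/3$. Thus $\kappa$
measures the departure from supersymmetry.

To prove the claim we use Girsanov's formula. By the Parisi equation its
exponent is $\int x(t)\,d\phi(t,X_t)$. Integrating by parts, $p_0$ is the
Gaussian density of mean $X_{q_0}$ and variance $\sigma^2$, multiplied by
$e^{\ell(y)}$, where
\begin{equation*}
\ell(y)={\rm const}+\phi(q,y)+\log\E_{\tilde W}\exp\Big[-\int_{(q_0,q]}
\phi\big(t,X_{q_0}+\theta_t(y-X_{q_0})+\beta\tilde W_t\big)\,dx(t)\Big].
\end{equation*}
Here $\theta_t=(t-q_0)/\e$ and $\tilde W$ is a Brownian bridge on $[q_0,q]$.
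All derivatives of $\ell$ are bounded. The bridge is centered with variance
$O(\e)$, so dropping it changes them by $O(\e)$. Therefore, for $k=2,3$,
\begin{equation*}
\ell^{(k)}(y_0)=x_k\tanh^{(k-1)}(y_0)+O(\e),\qquad
x_k=1-\int_{(q_0,q]}\theta_t^k\,dx(t)=x_c+O(\sqrt\e),
\end{equation*}
where fact (c) is used. The constants $x_k$ do not depend on $b$.

Next, $p=p_0-\varpi[(\omega\chi'p_0)'''+(\omega\chi''p_0)'']$. This gives
$|p/p_0-1|\le Cr_0^3+O(\sqrt\e)$ uniformly in $y$ and $b$. Hence
$\frac12\le p/p_0\le\frac32$ when $r_0$ and then $\e$ are small, which proves
positivity and the bound on $|\log R|$. It also gives
\begin{equation*}
\log(p/p_0)=\varpi\sigma^{-3}\chi'(y_0)H_3+O(\e^2)=\kappa u_0c_2H_3+O(\e^2).
\end{equation*}
Taylor expansion of $\ell$ now yields Eq.~(\ref{logR}), with
$u'=\beta x_2\e/2$ in place of $u$ and with an extra term $k_0+k_1\xi$ of
order at most $\sqrt\e$. The conditions $\int R\,{\cal D}\xi=1$ and
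$\int\xi R\,{\cal D}\xi=0$ force $k_0,k_1=O(\e^2+k_0^2+k_1^2)$, so this term
is $O(\e^2)$.

The condition $\E[s|b]=0$ then gives
\begin{equation}
s=c_1H_1+c_2H_2+O(\e),\qquad Q\equiv{\cal O}-c_1H_2=c_2H_3+O(\e).\label{sexp}
\end{equation}
These expansions can be differentiated in $\xi$. Under ${\cal D}\xi$ the
remainder in $s$ is orthogonal to $H_1$ and $H_2$, and $Q$ is orthogonal to
$1$ and $H_2$. It follows that $\E c_1^2=1+O(\e)$ and
$\E{\cal O}=2u'+O(\e^2)$. Hence $u=u'+O(\e^2)$, and the claim is proved.

For later use put
\begin{equation}
a=2\E c_2^2,\qquad w=\E c_1^3,\qquad A=-a-2wu,\qquad\zeta=\tfrac13-\kappa .
\end{equation}
Insert Eqs.~(\ref{logR}) and (\ref{sexp}) in $\E s^2$ and in $\E Q$. Terms odd
in $\xi$ drop out, and
\begin{equation}
\E c_1^2=1+A+O(\e^2),\qquad \E Q=3(1-\zeta)au+O(\e^{5/2}).\label{A}
\end{equation}
Finally, Eqs.~(\ref{marg}), (\ref{varpi}) and (\ref{feps}) give, up to
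factors $1+O(\sqrt\e)$,
\begin{equation}
w\simeq\beta^3\E_*\chi^3,\qquad a\simeq2wu_0,\qquad A\simeq-2a,\qquad
\beta x_c(f_\e-\feq)\simeq\kappa au_0^2 .\label{units}
\end{equation}

\section{The Quenched Computation}
\label{s:quenched}

We add independent Gaussian diagonal entries of variance $2/N$ to $J$, so
that it belongs to the Gaussian Orthogonal Ensemble (GOE). This changes $J$
by $o(1)$ in operator norm. It will be undone in Sec.~\ref{s:count}.

\subsection{The Ancestor}

Fix a mesh $d>0$. Let $t_0=0$ and $t_{j+1}=\min\{\Gamma(t_j)+d,\,q_0\}$. Since
$\Gamma(t)\ge t$, the sequence reaches $t_n=q_0$ in finitely many steps. Let
$\Delta M_0=M_0$ and $\Delta M_j=M_{t_j}-M_{t_{j-1}}$. Let $e_j$ be
$\Delta M_j$ normalized in $L^2$; for $h=0$ we omit $e_0$. The $e_j$ are
bounded and orthonormal. For $j<n$ let $g_j$ be the normalized increment
$W_{t_{j+1}}-W_{t_j}$. Let $g_n$ be one more independent standard Gaussian,
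which we include in the history $b$. Define a linear map on the span of the
$e_j$ by
\begin{equation}
{\sf J}e_j=g_j+\E[g_{j-1}e_j]\,e_{j-1},
\end{equation}
where the last term is absent for the first $j$. Given independent histories
$b_1,\dots,b_N$, a function of $b$ defines a vector, denoted by the same
symbol.

The histories can be coupled to $J$ so that
\begin{equation}
Je_j={\sf J}e_j+o(1),\qquad j\le n,\label{Je}
\end{equation}
and so that the block of $J$ orthogonal to the $e_j$ is the corresponding
block of a GOE matrix $\tilde J$ independent of the histories.

To see this, suppose that $J$ is known on $e_0,\dots,e_{j-1}$ and that $W$ is
known up to $t_j$ at every site. Then $e_j$ is known. By the law of large
numbers, orthonormalizing it against its predecessors changes it by $o(1)$.
The unexplored block of $J$ is still GOE. Applied to the orthonormalized
vector it gives a fresh standard Gaussian vector, up to a correction of norm
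$o(1)$ that auxiliary variables can supply. We take this vector as $g_j$ and
fill in $W$ on $[t_j,t_{j+1}]$ with independent bridges. The rest of $Je_j$ is
$\sum_{i<j}\ip{Je_i}{e_j}e_i+o(1)$, and only $i=j-1$ contributes. This proves
Eq.~(\ref{Je}).

The times were chosen so that $\E\Delta M_j^2=t_{j+1}-t_j$ for
$1\le j\le n-2$. Also, $\E[g_{j-1}\Delta M_j]$ is $\beta\sqrt{t_j-t_{j-1}}$
times the average of $\E\chi_t$ on $[t_{j-1},t_j]$. The function $\E\chi_t$ is
constant below $q_m$, so it varies by $O(d)$ on each step. The terms at the
two ends of the sum $m_0=\sum_j\Delta M_j$ give errors $O(\sqrt d)$. Thus, in
every $L^k$,
\begin{equation*}
{\sf J}m_0=W_{q_0}+\beta M_0\,\E\chi_0+\beta\int_0^{q_0}\E\chi_t\,dM_t+O(\sqrt d).
\end{equation*}
Integrating by parts with Eq.~(\ref{marg}), and comparing with
Eq.~(\ref{y0}), we obtain
\begin{equation}
\hat y_0\equiv\beta h+\beta{\sf J}m_0-\beta^2(1-q)m_0=y_0+O(\sqrt d).
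\label{haty}
\end{equation}

\subsection{Exact Matching at Finite Mesh}
\label{ss:match}

We need a density $\hat p(y|b)$ that satisfies exactly
\begin{equation}
\E[y|b]=\hat y_0,\qquad\E[\tanh y|b]=m_0,\qquad\E\tanh^2y=q.\label{match}
\end{equation}
Take $\hat p=(1-\sqrt d)\,p+\sqrt d\,p_1$. Under $p_1$ we require $\tanh y$ to
have mean $m_0$, and $y$ to have mean $y_1=y_0+(\hat y_0-y_0)/\sqrt d$.

For $p_1$ we mix the uniform densities on $[l_+,l_++1]$ and
$[-l_--1,-l_-]$, with $l_\pm\ge l_0=1+|\tanh^{-1}m_0|$. The first requirement
fixes the two weights, and each is at least $ce^{-2l_0}$. By the intermediate
value theorem the second can be met with $l_\pm\le Ce^{2l_0}(l_0+|y_1|)$.
Moreover $l_0\le|X_{q_0}|+C$, because $1-|m_0|\ge ce^{-2|X_{q_0}|}$. Hence
$p_1\le1$, and $p_1$ is supported in $[-B,B]$, where all moments of $B(b)$ are
bounded uniformly in $d$. We may take $B\ge1+|y_0|+|y_1|$.

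The last condition in Eq.~(\ref{match}) is restored by changing $\varpi$ by
$O(\sqrt d)$. In Sec.~\ref{ss:gen} we will make one more change, of relative
size at most $\sqrt d$, that preserves Eq.~(\ref{match}). As $d\to0$ the free
energy and the Plefka parameter of $\hat p$ tend to those of $p$.

When working with $\hat p$ we use $\hat y_0$ in Eq.~(\ref{vars}) and redefine
$R$ and $u$ accordingly. Then Eq.~(\ref{center}) remains exact. The
quantities $c_1$, $a$ and $w$ keep their previous values.

Draw $y_i$ independently from $\hat p(\cdot|b_i)$. We call $y$ {\em typical}
if the finitely many single-replica empirical averages used below are within
$o(1)$ of their expectations. The tolerance tends to zero slowly enough that
$y$ is typical with probability tending to one. Put
\begin{equation}
e_{n+1}=(\tanh y-m_0)/\sqrt\e,\qquad{\sf J}e_{n+1}=\xi+\beta(1-q)e_{n+1}.
\end{equation}
For typical $y$, Eqs.~(\ref{Je}) and (\ref{haty}) give
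${\cal T}(y)=\sigma({\sf J}e_{n+1}-Je_{n+1})+o(1)$. The vectors $s$ and $\xi$
are orthogonal, up to $o(1)$, to all $e_j$ and $g_j$ with $j\le n$. For
bounded $\tilde J$ it follows that
\begin{equation}
|\tilde Js-\xi-\bar cs|\le2\eta\quad\Longrightarrow\quad
Je_{n+1}={\sf J}e_{n+1}+O(\eta),\qquad|{\cal T}(y)|=O(\eta).\label{approx}
\end{equation}
We therefore give each typical $y$ the weight
\begin{equation}
K(y)=\exp\left[-\frac{N}{2\eta^2}\,|\tilde Js-\xi-\bar cs|^2\right].
\end{equation}

\subsection{Two Real Replicas}

From now on the overbar is the average over $\tilde J$ at fixed histories.
Up to the factor $(2\pi\eta^2)^{N/2}$, $\overline K$ is the density of
$\tilde Js+\eta g$ at the point $\xi+\bar cs$, with $g$ an independent
standard Gaussian vector. The covariance of this vector is $V+ss^T/N$, where
$V=|s|^2+\eta^2$. For arbitrary $s$ and $\xi$, the logarithm of the density
per site is therefore
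\begin{equation}
-\frac12\log(2\pi V)-\frac{|\xi|^2}{2V}-\frac{\bar c^2}2
+\frac{\big(\ip\xi s/V-\bar c\big)^2}{2(2-\eta^2/V)}+o(1).\label{one}
\end{equation}
In particular $\overline{K(y)}=K_Ne^{o(N)}$ for all typical $y$, with $K_N$
independent of $y$.

For two typical vectors define
\begin{equation}
\rho=\ip{s_1}{s_2},\quad
\xi_\pm=\frac{\xi_1\pm\xi_2}{\sqrt{2(1\pm\rho)}},\quad
s_\pm=\frac{s_1\pm s_2}{\sqrt{2(1\pm\rho)}},\quad
\vt_\pm=\frac{\eta^2}{1\pm\rho},\quad
{\cal O}_\pm=\xi_\pm s_\pm-\frac{s_1'+s_2'}2 .
\end{equation}
Write the empirical mean of ${\cal O}_\pm$ as $(2-\vt_\pm)u_\pm$. Up to
$o(1)$ we have $\rho\le1-\eta^2$, $|s_\pm|^2=1-\vt_\pm$ and
\begin{equation}
\sum_\pm\left[2(1\pm\rho)-\eta^2\right](u_\pm-u)=0.\label{lin}
\end{equation}
Only $\rho\ge-1/2$ will be needed. By Eq.~(\ref{lin}) there is one free
parameter besides $\rho$. We take it to be $\tau=\Delta_-$, where
\begin{equation}
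\Delta_\pm=a(k_\pm-1)+\vt_\pm-\eta^2+2w(u_\pm-u),\qquad
k_\pm=\frac{1\pm\rho^2}{1\pm\rho}.\label{Delta}
\end{equation}

At fixed $\eta$, $N^{-1}\log\overline{K_1K_2}$ is, up to $o(1)$, a continuous
function of the Gram matrix of $s_1,s_2,\xi_1,\xi_2$. We may thus give the
typical averages their exact values. Then $s_+\perp s_-$. The only
correlation between $\tilde Js_+$ and $\tilde Js_-$ is a positive one, between
$\ip{s_-}{\tilde Js_+}$ and $\ip{s_+}{\tilde Js_-}$. The values prescribed for
these two components are opposite, because
$\ip{s_1}{\xi_1}=\ip{s_2}{\xi_2}$. Dropping the correlation therefore gives an
upper bound, up to a factor independent of $N$. Applying Eq.~(\ref{one}) to
$(s_1\pm s_2)/\sqrt2$, we obtain
\begin{equation}
\frac{\overline{K_1K_2}}{K_N^2}\le e^{N\Psi_0+o(N)}
\prod_i\frac{{\cal D}_\rho(\xi_{1i},\xi_{2i})}{{\cal D}\xi_{1i}{\cal D}\xi_{2i}},
\qquad\Psi_0=\sum_\pm\Big(1-\frac{\vt_\pm}2\Big)u_\pm^2-(2-\eta^2)u^2.
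\label{two}
\end{equation}
Here ${\cal D}_\rho$ is the Gaussian law with unit variances and correlation
$\rho$. We write $\E_\rho$ for the average over it. Under this law $\xi_+$ and
$\xi_-$ are independent standard Gaussians.

For any multipliers $\lambda_\pm$ and $\nu$, the single-site function
\begin{equation}
F=\sum_\pm\Big\{u_\pm\big[{\cal O}_\pm-(2-\vt_\pm)u_\pm\big]
+\lambda_\pm\big[s_\pm^2-1+\vt_\pm\big]\Big\}
+\sum_{j=1,2}\Big\{\nu\big[Q(\xi_j)-\E Q\big]
-u\big[{\cal O}(\xi_j)-\E{\cal O}\big]\Big\}
\end{equation}
has empirical mean $o(1)$ on typical pairs with parameters $(\rho,\tau)$. We
multiply Eq.~(\ref{two}) by $\exp\sum_iF_i$ and integrate over both replicas
without restriction. The integral factorizes over the sites. By the law of
large numbers for the histories, pairs with parameters near $(\rho,\tau)$
contribute at an exponential rate at most
\begin{equation}
\Psi(\rho,\tau)=\Psi_0+\E\log\E_\rho\left[R(\xi_1)R(\xi_2)e^F\right],
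\label{Psi}
\end{equation}
up to an error that vanishes with the size of the neighborhood.

Finitely many neighborhoods suffice. Indeed, the Cauchy-Schwarz inequality
gives $\Psi_0\le\frac13(|\xi_+|^2+|\xi_-|^2)+C$. For small $d$ we also have
$\E\log\E_\rho[R(\xi_1)R(\xi_2)e^{3(\xi_+^2+\xi_-^2)/8}]\le C$, by the bound
on $\log R$ and the convergence argument of Sec.~\ref{ss:mesh}. Hence pairs
with $|\xi_+|^2+|\xi_-|^2$ above a suitable constant contribute at most
$e^{-N}$. For all other pairs $|\tau|\le C$.

\section{The Two-Replica Potential and its Properties}
\label{s:pot}

We show that, for small $\e$ and then small $d$, the multipliers can be
chosen so that
\begin{align}
\Psi(\rho,\tau)&\le-c\,\e^3(\rho^2+\tau^2),\label{B1}\\
\Psi(\rho,\tau)&\le au_0^2\,U(\rho)-c\tau^2+C\e^{7/2}.\label{B2}
\end{align}
These bounds hold for $-1/2\le\rho\le1-\eta^2$ and bounded $\tau$, uniformly
in $\eta\le\e^2$. The function $U$ is
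\begin{equation}
U(\rho)=\frac{\rho^2}{(1+\rho)^2(1+\rho^3)}
\left\{\frac{\rho(1-\rho)^3(4-\rho+\rho^2)}3
-\kappa\left[6(1-\rho^2)+(2-3\kappa)\rho(1+\rho)^2\right]\right\}.\label{U}
\end{equation}
On $[0,1]$ we have $\rho(1-\rho)^2\le4/27$, so the first term in braces is at
most $\frac{16}{81}(1-\rho^2)$. On the other hand
$6\kappa=\frac15>\frac{16}{81}$. On $[-1/2,0]$ the first term is non-positive
and the square bracket is positive. Hence
\begin{equation}
U(\rho)\le-c\rho^2\quad\hbox{on }[-\tfrac12,1],\qquad
U(1)=-\kappa\left(1-\tfrac32\kappa\right)=-\tfrac{19}{20}\kappa.\label{Usign}
\end{equation}
We first prove the bounds for the density $p$. They are transferred to
$\hat p$ in Sec.~\ref{ss:mesh}.

\subsection{Large Deviations of $u_\pm$}

Suppose that $|u_+|+|u_-|\ge\delta_1$, for a fixed $\delta_1>0$. Choose
$\lambda_\pm=-\frac23u_\pm^2$ and $\nu=0$. The inequality
$u_\pm\xi_\pm s_\pm-\frac23u_\pm^2s_\pm^2\le\frac38\xi_\pm^2$ provides an
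integrable bound in Eq.~(\ref{Psi}). As $\e\to0$ we have $R\to1$, $u\to0$ and
$s_\pm-c_1\xi_\pm\to0$. For $s_-$ the mean value theorem makes this uniform
up to $\rho=1$. Since $\beta^2\E_*\chi^2=1$, the potential is uniformly close
to
\begin{equation}
\sum_\pm\Big[\E_*\,{\cal G}(\beta u_\pm\chi)-\frac{\vt_\pm u_\pm^2}6\Big],
\qquad{\cal G}(z)=-\frac12\log\Big(1-2z+\frac43z^2\Big)-z-\frac{z^2}3 .
\end{equation}
Now ${\cal G}(0)=0$ and ${\cal G}'(z)=-\frac89z^3/(1-2z+\frac43z^2)$, so
${\cal G}(z)<0$ for $z\ne0$. Thus $\Psi$ is below a negative constant in this
region. Both bounds follow there for small $\e$.

\subsection{Cumulant Expansion}

For $|u_+|+|u_-|<\delta_1$ we fix a small constant $\lambda_0>0$ and choose
\begin{equation}
\lambda_\pm=-\lambda_0\Delta_\pm,\qquad\nu=\zeta u+\bar\nu,\qquad
\bar\nu=-\frac{u\,\zeta_\rho}{1+\rho^3},\qquad
\zeta_\rho=\zeta-\frac{\rho^2(1-\rho)}{1+\rho}.
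\end{equation}
At $\rho=\tau=0$ we have $u_\pm=u$, $\lambda_\pm=\nu=0$ and $F\equiv0$. Hence
$\Psi(0,0)=0$, and it is enough to compute $\Psi$ up to a constant.

By Eqs.~(\ref{logR}) and (\ref{sexp}), $\log R$ equals
$u{\cal O}-\zeta uQ+\e^2r$ plus a function of $b$ alone. Here $r=O(1)$ has
zero Gaussian mean. The part of the exponent in Eq.~(\ref{Psi}) that depends
on $\xi_1,\xi_2$ is thus
\begin{equation*}
G=G_1+G_2+G_3+\e^2[r(\xi_1)+r(\xi_2)],
\end{equation*}
\begin{equation*}
G_1=\sum_\pm u_\pm{\cal O}_\pm,\qquad G_2=\sum_\pm\lambda_\pm s_\pm^2,\qquad
G_3=\bar\nu\,[Q(\xi_1)+Q(\xi_2)].
\end{equation*}
Put $\bar u=|u_+|+|u_-|+\e$ and $\Lambda=|\lambda_+|+|\lambda_-|$. All $L^k$
norms of $G$ are $O(\bar u+\Lambda)$. For small $\delta_1$ and $\lambda_0$ we
also have $|G|\le C+(\xi_+^2+\xi_-^2)/10$. Therefore $\log\E_\rho e^G$ is given
by its first three cumulants, up to $O((\bar u+\Lambda)^4)$.

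Write $\partial_\pm=\partial/\partial\xi_\pm$. Then
\begin{equation*}
\partial_\pm s_\pm=\tfrac12(s_1'+s_2'),\qquad
\partial_+s_-\,\partial_-s_+=\tfrac14(s_1'-s_2')^2,
\end{equation*}
so ${\cal O}_\pm=\xi_\pm s_\pm-\partial_\pm s_\pm$. Gaussian integration by
parts gives, for a smooth function $Z$,
\begin{equation*}
\E_\rho[{\cal O}_\pm Z]=\E_\rho[s_\pm\partial_\pm Z],\qquad
\E_\rho G_1^2=\sum_{i=\pm}u_i^2\,\E_\rho s_i^2
+\sum_{i,j=\pm}u_iu_j\,\E_\rho[\partial_is_j\,\partial_js_i].
\end{equation*}
We combine these identities with Eqs.~(\ref{sexp}) and (\ref{A}) and with
$\E_\rho H_k(\xi_1)H_l(\xi_2)=k!\,\rho^k\delta_{kl}$. The remainder in $s_-$ is
$O(\e)$ uniformly up to $\rho=1$, again by the mean value theorem. After
averaging over $b$ we find
\begin{align*}
\E_\rho G&=\sum_\pm\lambda_\pm(1+A+ak_\pm),\\
\tfrac12\Var G_1&=\sum_\pm u_\pm^2\left[1+A+\tfrac12a(k_\pm+1+\rho)\right]
+a(1-\rho)u_+u_-,\\
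\Cov(G_1,G_2)&=2w\sum_\pm\lambda_\pm u_\pm,\\
\Cov(G_1,G_3)+\tfrac12\Var G_3&=3a\bar\nu\sum_\pm u_\pm(1\pm\rho^2)
+3a\bar\nu^2(1+\rho^3),\\
\tfrac16\E_\rho(G-\E_\rho G)^3&=\tfrac43w\sum_\pm u_\pm^3 .
\end{align*}
Each line holds up to an error
\begin{equation}
{\cal E}=O\big(\Lambda^2+\Lambda\bar u^2+\sqrt\e\,\bar u^3+\bar u^4\big).
\end{equation}
In the covariances with $G_2$ the terms linear in $c_2$ vanish by parity.

Only one other term is not of order $\cal E$. It is the covariance of $G_1$
with the remainder $r$, and it equals
$\e^2\,\E\big[c_1\int rH_2\,{\cal D}\xi\big]\sum_\pm(1\pm\rho)u_\pm+{\cal E}$. By
Eq.~(\ref{lin}) this is a constant, up to $\cal E$. Collecting all terms,
\begin{align}
\Psi={}&{\rm const}+\sum_\pm\left\{u_\pm^2\Big[A+\frac{\vt_\pm}2
+\frac a2(k_\pm+1+\rho)\Big]+\frac43wu_\pm^3-\lambda_0\Delta_\pm^2\right\}
+a(1-\rho)u_+u_-\nonumber\\
&+3a\bar\nu\Big[\sum_\pm u_\pm(1\pm\rho^2)-2(1-\zeta)u\Big]
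+3a\bar\nu^2(1+\rho^3)+{\cal E}.\label{cubic}
\end{align}

Let $\vt=\vt_-$, and note that $\vt_+\le2\e^4$. By Eqs.~(\ref{Delta}) and
(\ref{units}),
\begin{equation}
u_\pm=u_0(2-k_\pm)+\frac{\Delta_\pm-\vt_\pm}{2w}+O(\e^{3/2}).\label{upm}
\end{equation}
Take $\lambda_0$ so small that the error $O(\Lambda^2)$ is at most half of
$\lambda_0\sum_\pm\Delta_\pm^2$. Then take a small $\delta_0$, and
$\delta_1\ll\delta_0$. If $\vt\ge\delta_0$, we have $\Delta_-\ge\delta_0/2$, so
$\Psi\le-c\delta_0^2+C\delta_1^2$ is below a negative constant.

If $\vt<\delta_0$, all the variables are small. Dropping $\Delta_\pm$ from
Eq.~(\ref{upm}) changes the cubic terms by
$O(|\Delta|(\e+\vt+|\Delta|)^2)$. This error and $\cal E$ are absorbed by a
fraction of $\lambda_0\sum_\pm\Delta_\pm^2$, at the cost
$O(\sqrt\e\,(\e+\vt)^3+\vt^4)$. Two cases remain.

For $\vt\le\e^2$ we insert $u_\pm=u_0(2-k_\pm)$, $A=-2a$ and $2wu_0=a$ in
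Eq.~(\ref{cubic}), and subtract the value at $\rho=0$. The result is $au_0^2$
times
\begin{equation}
-\frac{\rho^2\,(2+\rho-\rho^2-\rho^3+\rho^4/3)}{(1+\rho)^3}
+3\zeta^2-\frac{3\zeta_\rho^2}{1+\rho^3}.
\end{equation}
The first term comes from the first line of Eq.~(\ref{cubic}), and the other
two from the second line. With $\zeta=1/3-\kappa$, their sum is $U(\rho)$.

For $\vt>\e^2$ we have $1-\rho=\eta^2/\vt<\e^2$. After dropping $\Delta_-$,
Eq.~(\ref{upm}) reads $u_-=-\vt/2w+O(\e^{3/2})$. Within the stated errors, the
only additional contribution is
$\frac12\vt u_-^2+\frac43wu_-^3=-\vt^3/24w^2$. It is negative, and it absorbs
the errors containing $\vt$ up to $O(\e^{7/2})$. This proves Eq.~(\ref{B2}).

\subsection{Neighborhood of the Uncorrelated Point}

Outside any fixed neighborhood of $\rho=\tau=0$, Eq.~(\ref{B1}) follows from
Eqs.~(\ref{B2}) and (\ref{Usign}). Near this point the additive error
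$\e^{7/2}$ must be removed.

The gradient of $\Psi$ vanishes exactly at the origin. Indeed, the first
variation there is $\delta\Psi_0+\E[\delta F+\xi_1\xi_2\,\delta\rho]$, with the
two replicas independent given $b$. By Eq.~(\ref{center}), $\xi_1\xi_2$ and
every square bracket in $F$ have mean zero at the origin. What remains
involves the variations of $u_\pm$, of $\vt_\pm$ and of
$\E{\cal O}_\pm=\E[\xi s]/(1\pm\rho)-\bar c$. These are opposite for the two
signs, and they cancel.

Next, all derivatives of $\Psi$ are bounded near the origin, uniformly in
$\e$ and $\eta$. To see this, write the inner average in Eq.~(\ref{Psi}) with
respect to $R\,{\cal D}\xi_1\,R\,{\cal D}\xi_2$. The exponent is then analytic
in $(\rho,\tau)$ and bounded by $C(|\rho|+|\tau|)(1+\xi_1^2+\xi_2^2)$. So the
average stays within $1/2$ of one on a complex neighborhood of fixed size,
and Cauchy's estimates apply.

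Equation (\ref{lin}) gives $\sum_\pm(1\pm\rho)\Delta_\pm=O(\eta^2)$. Near the
origin the expansion above is therefore two-sided:
$\Psi=au_0^2U(\rho)+O(\tau^2+\e^{7/2})$. Taylor's formula at $\tau=\e^{7/4}$
gives $\partial_\tau\Psi(\rho,0)=O(\e^{7/4})$. Equation (\ref{B2}) at $\tau=\e$
then gives $\partial_\tau^2\Psi(\rho,0)\le-c$.

We now use the Landau-Kolmogorov inequality. If a function is bounded by
$\delta\le1$ on a fixed interval and its $k$-th derivative is bounded by a
constant, then its $j$-th derivative is $O(\delta^{1-j/k})$. We take $k$ large
and apply this to $\Psi(\rho,0)-au_0^2U(\rho)$ and to
$\partial_\tau\Psi(\rho,0)$. Since $\Psi$ and its gradient vanish at the origin,
we obtain
\begin{equation*}
|\Psi(\rho,0)-au_0^2U(\rho)|\le C\e^{13/4}\rho^2,\qquad
|\partial_\tau\Psi(\rho,0)|\le C\e^{13/8}|\rho| .
\end{equation*}
Hence $\Psi\le-c\e^3\rho^2+C\e^{13/8}|\rho\tau|-c\tau^2$ on a neighborhood of
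fixed size. The middle term is at most $C\e^{1/8}(\e^3\rho^2+\tau^2)$, and
Eq.~(\ref{B1}) follows.

\subsection{Finite Mesh}
\label{ss:mesh}

Fix $\e$, and use for $\hat p$ the same multipliers as functions of
$(\rho,\tau)$. On any set where $B$ is bounded, the integrand of
Eq.~(\ref{Psi}) converges to its previous value as $d\to0$. The convergence is
locally uniform in $\xi_\pm$ and uniform in $\rho$, $\tau$ and $\eta$.

Including the Gaussian weight, the integrand is at most
$\exp[C_\e B^2-c(\xi_+^2+\xi_-^2)]$, and its integral is at least
$\exp(-C_\e B^2)$. So the logarithm of the integral is bounded by a polynomial
in $B$. The same holds for its first two derivatives near the origin. All
moments of $B$ are bounded. Hence $\Psi$ converges uniformly, and in $C^2$ near
the origin, uniformly in $\eta$.

The potential and its gradient still vanish exactly at the origin, because
$\hat p$ satisfies Eq.~(\ref{center}). Therefore Eqs.~(\ref{B1}) and
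(\ref{B2}) hold for $\hat p$, with different constants, when $d$ is small.

\section{Nondegeneracy of the Hessian}
\label{s:hess}

To pass from approximate solutions to exact ones we need the Jacobian to be
invertible in a whole neighborhood. The condition $\xP>0$ controls the bulk of
the spectrum. The isolated eigenvalues require a separate argument.

\subsection{The Isolated Eigenvalues}
\label{ss:gen}

Let $\cal V$ be the span of the orthonormal variables $e_0,\dots,e_{n+1}$. It
contains $m=\tanh y$. Put $Y=\beta{\sf J}-\beta^2(1-q)$; the form $\E[v\,Yv']$
is symmetric on $\cal V$. On ${\cal V}\times{\cal V}$ consider the quadratic
form
\begin{equation}
{\cal Q}(v,v')=\E[\chi\varphi^2]-2\E[vv']-\E[v\,Yv]+2\beta^2(\E[mv])^2,
\qquad\varphi=Yv+v'.\label{Qform}
\end{equation}
We show that an arbitrarily small change of $\hat p$ makes $\cal Q$
nonsingular.

We use changes $\delta\hat p=\alpha(b)\,k(y)$ that preserve the normalization,
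Eq.~(\ref{match}) and $\E[ym]$. Here $k$ is smooth with compact support, and
$\alpha$ is bounded and vanishes for large $|X_{q_0}|$. The ratio
$\delta\hat p/\hat p$ is then bounded. In the coordinates given by the $e_j$,
such a change affects only the first term of $\cal Q$.

Suppose that $(v,v')\neq0$ lies in the kernel of $\cal Q$. Write
$\varphi=\varphi_0(b)+\varphi_1y+\varphi_2m$, with $\varphi_1$ and $\varphi_2$
constant. The ten functions
\begin{equation*}
1,\quad y,\quad m,\quad ym,\quad\chi,\quad\chi y,\quad\chi m,\quad
\chi y^2,\quad\chi ym,\quad\chi m^2
\end{equation*}
are linearly independent. So $k$ can be chosen orthogonal to any nine of them
and not to the tenth.

If $\varphi_1\ne0$ we single out $\chi y^2$, and if $\varphi_2\ne0$ we single
out $\chi m^2$. In both cases any $\alpha$ with $\E\alpha\ne0$ changes
$\E[\chi\varphi^2]$.

If $\varphi_1=\varphi_2=0$ we single out $\chi$, and take $\E\alpha=0$ and
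$\E[\alpha\varphi_0^2]\ne0$. This is possible unless $|\varphi_0|$ is constant.
But $\varphi_0$ is the Gaussian variable $\beta\sum_{j\le n}v_jg_j$ plus a
bounded one, so a constant $|\varphi_0|$ forces $v=0$. Stationarity in $v'$
then gives $\E[\chi v'^2]=0$. Thus $v'=0$, a contradiction.

In every case there is a change for which $\delta{\cal Q}$ does not vanish on
the kernel of $\cal Q$. Any sufficiently small nonzero multiple of it increases
the rank. After finitely many steps $\cal Q$ is nonsingular. This fixes
$\hat p$.

\subsection{Invertibility in a Neighborhood}

Draw $y$ from $\hat p$. Then draw $\tilde J$ from the GOE reweighted by
$K(y)$. We call this the {\em planted} law. Under it,
$\tilde Js-\xi-\bar cs$ is Gaussian, with mean of norm $O(\eta^2)$ and
covariance at most $\eta^2$. So Eq.~(\ref{approx}) applies with probability
tending to one. The reweighting involves only $\tilde Js$. Hence the block of
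$J$ orthogonal to $\cal V$ is that of a GOE matrix $J'$ independent of all site
variables.

We claim that there is $\gamma>0$ with the following property. For all small
$\eta$, with planted probability tending to one,
\begin{equation}
|(1+{\sf A}\tilde\chi)z|\ge\gamma|z|\quad\hbox{for all $z$ and all
$\tilde\chi\in[0,1]^N$ with }|\tilde\chi-\chi|\le\gamma.\label{gap}
\end{equation}

Let ${\sf A}_0=\beta^2(1-q)-\beta J'$ and
${\sf G}=(1+{\sf A}_0\chi)^{-1}{\sf A}_0$. Write $\approx$ for equality up to
terms that vanish with $\gamma$ and $\eta$, after $N\to\infty$. Call a vector
{\em sparse} if it has at most $\gamma N$ nonzero entries. In the Appendix we
deduce two properties from $\xP>0$. Both hold with probability tending to one.

(G1) The matrix ${\sf B}=1+\chi^{1/2}{\sf A}_0\chi^{1/2}$ is bounded below by a
positive constant, and $\sf G$ is bounded.

(G2) $\ip{z}{{\sf G}z'}\approx0$ uniformly over bounded $z$ and $z'$, each of
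which is either sparse or in a given space of fixed dimension, independent of
$J'$.

We apply (G2) with the space spanned by $\cal V$, $Y{\cal V}$, $\chi{\cal V}$
and $\chi Y{\cal V}$.

Suppose that a unit vector $z$ violates Eq.~(\ref{gap}). The set $I$ of sites
where $|\tilde\chi_i-\chi_i|>\sqrt\gamma$ has at most $\gamma N$ elements. Hence
$\mu=\tilde\chi z\approx\chi z+\mu'$, where $\mu'$ is supported in $I$ and
$|\mu'|\le|z1_I|$. Let $v$ be the projection of $\mu$ on $\cal V$. By
Eqs.~(\ref{Je}) and (\ref{approx}),
\begin{equation*}
{\sf A}\mu\approx{\sf A}_0(\mu-v)-\varphi,\qquad\varphi=Yv+v',
\end{equation*}
for some bounded $v'\in{\cal V}$. We have $z+{\sf A}\mu\approx0$ and
$(1+{\sf A}_0\chi)^{-1}=1-{\sf G}\chi$. Therefore
\begin{equation}
z\approx\varphi+{\sf G}(v-\mu'-\chi\varphi).\label{z}
\end{equation}
Take the scalar product with $z1_I$. Property (G2) and the uniform
integrability of $\varphi^2$ give $|z1_I|\approx0$. Hence $\mu'\approx0$.

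Now let $e\in{\cal V}$ be a unit vector. We insert Eq.~(\ref{z}) in the
relations $\ip e\mu=\ip ev$ and $\ip{e}{z+{\sf A}\mu}\approx0$, and use (G2)
again. This gives
\begin{equation*}
\E[e\chi\varphi]\approx\E[ev],\qquad
\E[e\varphi]-\E[(Ye)\chi\varphi]-2\beta^2\E[em]\,\E[mv]\approx0 .
\end{equation*}
These equations say that $\nabla{\cal Q}(v,v')\approx0$. Since $\cal Q$ is
nonsingular, $v\approx0$ and $v'\approx0$. Equation (\ref{z}) then gives
$z\approx0$. This is impossible for small $\gamma$ and $\eta$, and
Eq.~(\ref{gap}) is proved.

The matrix $1+\chi^{1/2}{\sf A}\chi^{1/2}$ differs from $\sf B$ by a matrix of
rank at most $2\dim{\cal V}$, up to $o(1)$. By (G1), the Hessian at $y$ has at
most $2\dim{\cal V}$ negative eigenvalues.

\section{Counting the Exact Solutions}
\label{s:count}

Call $y$ {\em regular} if it is typical, satisfies $|{\cal T}(y)|\le C\eta$ and
Eq.~(\ref{gap}), and obeys the last bound on the negative eigenvalues. Let $Z$
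be the total mass of the measure $K(y)\prod_i\hat p(y_i|b_i)\,dy_i$ on the
regular vectors. All statements below hold for a set of histories whose
probability tends to one.

By Sec.~\ref{s:hess}, $\overline Z\ge K_Ne^{-o(N)}$. Under the product of any
measure with itself, the mean of $\rho=\ip{s_1}{s_2}$ is non-negative. Since
$\rho\le1$, pairs with $\rho\ge-1/2$ carry at least one third of $Z^2$.
Equation (\ref{B1}) therefore gives
\begin{equation}
\overline{Z^2}\le K_N^2e^{o(N)}.
\end{equation}
Let $Z_{\rm near}$ be the part of $Z^2$ that comes from $\rho\ge1-3\sqrt\e$. By
Eqs.~(\ref{B2}) and (\ref{Usign}), for a suitable $C$,
\begin{equation}
\overline{Z_{\rm near}}\le K_N^2\,e^{-N(S+2\e^4)},\qquad
S=\tfrac{19}{20}\kappa au_0^2-C\e^{7/2}.
\end{equation}
By Eq.~(\ref{units}), $S$ has the form (\ref{mainS}).

The Paley-Zygmund inequality shows that $Z\ge\overline Z/2$ with probability
$e^{-o(N)}$. Markov's inequality shows that
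$Z_{\rm near}>K_N^2e^{-N(S+\e^4)}$ with probability at most $e^{-N\e^4}$. Hence
$Z^2/Z_{\rm near}\ge e^{NS}$ with probability $e^{-o(N)}$.

On this event, take a maximal family of regular vectors whose values of $s$ are
$\e^{1/4}$-separated. Assign each regular vector to the nearest member of the
family. Two vectors in the same cell have $|s_1-s_2|\le2\e^{1/4}$, and so
$\rho\ge1-3\sqrt\e$. By the Cauchy-Schwarz inequality, the number of cells is
at least $Z^2/Z_{\rm near}$. Thus, with probability $e^{-o(N)}$, there are at
least $e^{NS}$ regular vectors whose magnetizations are $\e^{3/4}$-separated.

This event can be enlarged to one of high probability. The Frobenius distance
from $\tilde J$ to a given set is a $\sqrt{2/N}$-Lipschitz function of standard
Gaussian variables. By Gaussian concentration, the $\eta$-neighborhood of a set
of probability $e^{-o(N)}$ has probability tending to one. Now remove the
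diagonal of $J$. With probability tending to one, the true coupling matrix is
within $2\eta$, in operator norm, of a matrix that has $e^{NS}$ separated
regular vectors.

Let $y$ be one of them, and take $\eta\ll\gamma^2$. For the true couplings we
still have $|{\cal T}(y)|\le C\eta$. Both $\chi$ and $\sf A$ are Lipschitz
functions of $y$. By Eq.~(\ref{gap}), the inverse Jacobian therefore has norm
at most $2/\gamma$ on a ball of radius $c\gamma$ around $y$. Along the flow
\begin{equation*}
\dot y=-(1+{\sf A}\chi)^{-1}{\cal T}(y)
\end{equation*}
the residual $\cal T$ decays as $e^{-t}$, and the length of the path is at most
$2C\eta/\gamma$. The flow thus stays in the ball and converges to an exact TAP
solution.

For small $\eta$ the solutions obtained in this way are
$\frac12\e^{3/4}$-separated. Since $f-\feq$ is of order $\e^3$, this is
property (iii). The Plefka parameter and the right side of Eq.~(\ref{fsite})
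are Lipschitz in $y$, so (i) holds when $d$ and $\eta$ are small. The inverse
Hessian $\chi(1+{\sf A}\chi)^{-1}$ has norm at most $2/\gamma$. No eigenvalue
crosses zero during the change of couplings or along the flow, so the number of
negative eigenvalues is unchanged. After decreasing $\gamma$ we obtain (ii).
The Theorem is proved.

\section{Conclusions}

We have shown that a typical SK sample has exponentially many TAP solutions
with $\xP>0$, at every point of the spin-glass phase and at free energies
arbitrarily close to equilibrium. The instability found in
Ref.~[\onlinecite{CLPR}] therefore does not extend to the complexity itself.
The states counted here behave as that paper required of an alternative to the
supersymmetric solution: they reach down to $\feq$, and their Plefka parameter
is positive and tends to zero there.

The mechanism is contained in Eq.~(\ref{Lid}). The operator $L$ leaves the
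ancestor unchanged and raises the self-overlap by an amount of order $\e^3$.
The Parisi solution is marginal, so self-consistency can be restored only by a
much larger shift of $q$, of order $\e^{3/2}$. This shift opens the Plefka gap
and explains the square root in Eq.~(\ref{mainP}).

The result is a lower bound, and we do not determine $\Sigma(f)$. The factor
$19/20$ is $1-3\kappa/2$. It would tend to one, giving the supersymmetric
slope, as $\kappa\to0$. In that limit, however, $U$ becomes positive on
$(0,1)$ and our second moment bound fails. We have also not shown that the
solutions are minima, only that the number of unstable directions stays
bounded. Their gap $\gamma$ may be very small and they need not be the most
numerous solutions, so they are compatible with the predicted marginality of
the dominant states.\cite{ABM,MLC,DCL}

\section*{Appendix}

We prove (G1) and (G2). The diagonal matrix $\chi$ is independent of $J'$, with
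$\E\chi=1-q$ and $\beta^2\E\chi^2<1$. In this Appendix constants may depend on
the law of $\chi$.

The increments of the Gaussian process $\ip{z}{J'z}$ are dominated by those of
$2|z|\ip gz$, with $g$ a standard Gaussian vector. Indeed, $N$ times the
difference of their variances is
$2(|z|^2-|z'|^2)^2+4(|z||z'|-\ip z{z'})^2$. For $k>0$ we also have
\begin{equation*}
2\beta|z|\ip gz-\beta^2(1-q)|z|^2\le\beta^2k|z|^2+\frac{\ip gz^2}{1-q+k}.
\end{equation*}
Apply the Sudakov-Fernique inequality on the image of the unit ball under
$\chi^{1/2}$, followed by Gaussian concentration. Up to $o(1)$, the largest
eigenvalue of $1-{\sf B}$ is then at most that of
\begin{equation*}
\beta^2k\chi+\frac{\chi^{1/2}gg^T\chi^{1/2}}{N(1-q+k)} .
\end{equation*}
For $\beta^2k<1$, this eigenvalue stays below a constant smaller than one if
\begin{equation*}
\E\frac{\chi}{1-\beta^2k\chi}<1-q+k .
\end{equation*}
The left side is $1-q+k\beta^2\E\chi^2+O(k^2)$, so the inequality holds for
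small $k$. Since
${\sf G}={\sf A}_0-{\sf A}_0\chi^{1/2}{\sf B}^{-1}\chi^{1/2}{\sf A}_0$, property
(G1) follows. The same bound holds uniformly if $\beta$ is lowered at fixed
$\chi$.

Put $\tilde g=N^{-1}{\rm Tr}\,\chi{\sf B}^{-1}$. We use the Schur complement
formula, the concentration of Gaussian quadratic forms, and the identity
$\chi^{1/2}{\sf G}\chi^{1/2}=1-{\sf B}^{-1}$. They give, uniformly in $i$,
\begin{equation*}
({\sf B}^{-1})_{ii}=\frac1{1+\chi_i\pi_i},\qquad
{\sf G}_{ii}=\pi_i({\sf B}^{-1})_{ii},\qquad
\pi_i=\beta^2(1-q-\tilde g)+o(1).
\end{equation*}
As long as $\tilde g$ is near $1-q$, it therefore satisfies
\begin{equation*}
\tilde g=\E\frac{\chi}{1+\beta^2\chi(1-q-\tilde g)}+o(1).
\end{equation*}
The value $1-q$ is a root of the limiting equation. It is simple because
$\beta^2\E\chi^2<1$, and it remains uniformly isolated as $\beta$ is lowered to
zero at fixed $\chi$. By (G1), $\tilde g$ is Lipschitz along this path, and it
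equals $1-q+o(1)$ at $\beta=0$. Hence $\tilde g=1-q+o(1)$ along the whole path,
and ${\sf G}_{ii}=o(1)$.

Now condition $J'$ on the set where $\|J'\|\le3$ and ${\sf B}\ge c$. This set
is convex, and its probability tends to one. It is invariant under conjugation
by diagonal matrices of signs. The conditional mean of $\sf G$ is therefore
diagonal, and so it is $o(1)$ in operator norm. On this set $\sf G$ is a
Lipschitz function of $J'$. A Gaussian measure conditioned on a convex set
retains Gaussian concentration. Hence, for fixed unit vectors $z$ and $z'$,
\begin{equation*}
{\rm Prob}\big(|\ip{z}{{\sf G}z'}|>t+o(1)\big)\le2e^{-cNt^2}.
\end{equation*}
The unit vectors in (G2) lie in at most $e^{CN\gamma\log(1/\gamma)}$ subspaces,
each of dimension at most $\gamma N$. A union bound over $\frac14$-nets of the
unit spheres of these subspaces gives
$|\ip{z}{{\sf G}z'}|\le C\sqrt{\gamma\log(1/\gamma)}$ for all of them. This is
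(G2).

\begin{thebibliography}{99}
\bibitem{SK} D. Sherrington and S. Kirkpatrick, Phys. Rev. Lett. {\bf 35},
1792 (1975).
\bibitem{TAP} D. J. Thouless, P. W. Anderson and R. G. Palmer, Philos. Mag.
{\bf 35}, 593 (1977).
\bibitem{Plefka} T. Plefka, J. Phys. A {\bf 15}, 1971 (1982).
\bibitem{BM} A. J. Bray and M. A. Moore, J. Phys. C {\bf 13}, L469 (1980).
\bibitem{CGPM} A. Cavagna, I. Giardina, G. Parisi and M. M\'ezard, J. Phys. A
{\bf 36}, 1175 (2003).
\bibitem{CLPR} A. Crisanti, L. Leuzzi, G. Parisi and T. Rizzo, {\em Quenched
computation of the complexity of the Sherrington-Kirkpatrick model},
arXiv:cond-mat/0309256.
\bibitem{ABM} T. Aspelmeier, A. J. Bray and M. A. Moore, Phys. Rev. Lett.
{\bf 92}, 087203 (2004).
\bibitem{MLC} M. M\"uller, L. Leuzzi and A. Crisanti, Phys. Rev. B {\bf 74},
134431 (2006).
\bibitem{DCL} T. De Chirico and L. Leuzzi, arXiv:2609.04006 and
arXiv:2612.23434.
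\bibitem{FMM} Z. Fan, S. Mei and A. Montanari, {\em TAP free energy, spin
glasses, and variational inference}, arXiv:1808.07890.
\bibitem{Bou1} J. Boursier, {\em The Legendre structure of the TAP complexity
for the Ising spin glass}, arXiv:2604.20660.
\bibitem{Bou2} J. Boursier, {\em Large deviations for the maximum of the
generalized TAP free energy}, arXiv:2607.29330.
\bibitem{Pei} Y. R. Pei, {\em TAP states at upper deviations of the free
energy}, arXiv:2610.06490.
\bibitem{Subag} E. Subag, {\em The complexity of spherical $p$-spin models: a
second moment approach}, arXiv:1504.02251.
\bibitem{flip} D. Minzer, A. Sah and M. Sawhney, {\em On perfectly friendly
bisections of random graphs} (2023); Y. Dandi, D. Gamarnik and
L. Zdeborov\'a, {\em Maximally-stable local optima in random graphs and spin
glasses} (2023).
\bibitem{Bolt1} E. Bolthausen, Commun. Math. Phys. {\bf 325}, 333 (2014).
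\bibitem{Mon} A. Montanari, {\em Optimization of the Sherrington-Kirkpatrick
Hamiltonian}, arXiv:1812.10897.
\bibitem{Sel} M. Sellke, {\em Optimizing mean field spin glasses with external
field}, arXiv:2105.03506.
\bibitem{Bolt2} E. Bolthausen, {\em A Morita type proof of the
replica-symmetric formula for SK}, arXiv:1809.07972.
\bibitem{DS} J. Ding and N. Sun, {\em Capacity lower bound for the Ising
perceptron}, arXiv:1809.07742.
\bibitem{Frieze} A. M. Frieze, Discrete Math. {\bf 81}, 171 (1990).
\bibitem{CFM} M. Celentano, Z. Fan and S. Mei, {\em Local convexity of the TAP
free energy and AMP convergence for $Z_2$-synchronization}, arXiv:2106.11428.
\bibitem{Lop1} P. Lopatto, {\em Full replica symmetry breaking in the
Sherrington-Kirkpatrick model}, arXiv:2607.11756.
\bibitem{Lop2} P. Lopatto, {\em Parisi measure of the Sherrington-Kirkpatrick
model with external field}, arXiv:2610.00127.
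\bibitem{Ton} F. L. Toninelli, Europhys. Lett. {\bf 60}, 764 (2002).
\bibitem{SD} H.-J. Sommers and W. Dupont, J. Phys. C {\bf 17}, 5785 (1984).
\bibitem{Tal} M. Talagrand, Ann. Math. {\bf 163}, 221 (2006).
\bibitem{AC} A. Auffinger and W.-K. Chen, Probab. Theory Relat. Fields
{\bf 161}, 817 (2015), and Commun. Math. Phys. {\bf 335}, 1429 (2015). These
facts are collected in Sec.~2 of Refs.~[\onlinecite{Lop1,Lop2}].
\end{thebibliography}

\end{document}
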